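\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\prj}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\MNA}{M^{\mathrm{NA}}}
\newcommand{\JNA}{J^{\mathrm{NA}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Constant scalar curvature K\"ahler metrics on blow-ups of surfaces\\ up to almost full packing}
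\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $(Y,H)$ be any polarised surface, and blow up very general points of $Y$. We prove that there is a constant $R=R(Y,H)$ such that the class $H-\sum e_iE_i$ contains a constant scalar curvature K\"ahler metric whenever $\sum e_i\ge R$ and $H^2-\sum e_i^2>R\max e_i$. The weights are otherwise arbitrary, and the blow-up may remove all but an arbitrarily small part of the volume. For the projective plane it suffices that $\sum e_i\ge3$ and $1-\sum e_i^2>6\max e_i$. We also relate the remaining classes of non-positive scalar curvature to the $(-1)$-curves conjecture.
\end{abstract}

\tableofcontents

\section{Introduction and the statement of the results}

\subsection{Constant scalar curvature K\"ahler metrics on blow-ups}

Let $Y$ be a smooth complex projective surface with an ample line bundle $H$. Let $\sigma:X\to Y$ be the blow-up of distinct points $p_1,\dots,p_r$, with exceptional curves $E_1,\dots,E_r$. Given positive real \textit{weights} $e_1,\dots,e_r$, put
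\begin{equation}\label{class}
L:=H-\sum_{i=1}^re_iE_i ,\qquad\text{so that}\qquad L^2=H^2-\sum_ie_i^2,\qquad K_X\cdot L=K_Y\cdot H+\sum_ie_i .
\end{equation}
Here and below we omit pullbacks from the notation. The average scalar curvature of a K\"ahler metric in $L$ has the sign of $-K_X\cdot L$.

A given K\"ahler class need not contain a constant scalar curvature K\"ahler (cscK) metric, but the obstructions disappear once the equation is sufficiently twisted. Hashimoto \cite{has}, and Zeng \cite{zeng} in a special case, showed that $S(\omega)-R\Lambda_\omega\alpha=\text{const}$ is solvable for all large $R$ if $\Lambda_\omega\alpha=\text{const}$ is solvable. This starts the continuity method of X.X.~Chen \cite{chen}. The twist has the effect of adding $R[\alpha]$ to the canonical class. By (\ref{class}), blowing up also increases the degree of the canonical class, and it does so without changing the equation. One may therefore hope that a large total weight $\sum e_i$ does for cscK metrics what a large twist does for twisted ones.

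\begin{problem}\label{prob}
Suppose that the points $p_i$ are in general position. For which weights does the class (\ref{class}) contain a cscK metric?
\end{problem}

The gluing theorems of Arezzo--Pacard \cite{ap} start from a cscK metric on $Y$, and apply when the weights are below a threshold that depends on the points. Scalar-flat metrics on suitable blow-ups of ruled surfaces were constructed by Kim--LeBrun--Pontecorvo \cite{klp} and Rollin--Singer \cite{rs}. More recently, Sj\"ostr\"om Dyrefelt \cite{sd} studied cscK metrics on birational models of arbitrary projective varieties. Our concern is not whether some blow-up is cscK in some class, but how much of the K\"ahler cone of a general blow-up is covered by cscK classes. The main result is the following.

\begin{theorem}\label{main}
For every polarised surface $(Y,H)$ there is a constant $R=R(Y,H)>0$ with the following property. Let $X$ be the blow-up of $Y$ at any number of very general points. Then for all positive real weights with
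\begin{equation}\label{hyp}
\sum_ie_i\ge R\qquad\text{and}\qquad H^2-\sum_ie_i^2>R\max_ie_i ,
\end{equation}
the class $H-\sum e_iE_i$ is K\"ahler and contains a cscK metric.
\end{theorem}

``Very general'' means outside a countable union of proper subvarieties of $Y^r$, and this union does not depend on the weights. No stability of $(Y,H)$ is assumed, and the ratios $e_i/e_j$ are unrestricted. For the plane the result is explicit, and it extends down to the scalar-flat classes.

\begin{theorem}\label{plane}
Let $X$ be the blow-up of $\prj^2$ at very general points, and let $H$ be the class of a line. For all positive real weights with
\[
\sum_ie_i\ge3\qquad\text{and}\qquad1-\sum_ie_i^2>6\max_ie_i ,
\]
the class $H-\sum e_iE_i$ is K\"ahler and contains a cscK metric.
\end{theorem}

The first inequality says exactly that the scalar curvature is non-positive. The second should be compared with the condition $1-\sum e_i^2>0$, which every K\"ahler class satisfies. The comparison is clearest for equal weights.

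\begin{corollary}\label{equal}
On the blow-up of $Y$ at $r$ very general points, the class $H-e\sum E_i$ contains a cscK metric whenever
\[
\frac Rr\le e\le\sqrt{\frac{H^2}r}-\frac Rr .
\]
For $(Y,H)=(\prj^2,\mathcal O(1))$ this holds with $R=3$.
\end{corollary}

\begin{remark}
The class $H-e\sum E_i$ can only be K\"ahler for $0<e<\sqrt{H^2/r}$, and the right endpoint corresponds to a full packing of $Y$ by $r$ equal balls. Corollary \ref{equal} covers this interval up to a proportion $O(r^{-1/2})$. The whole interval is now known to consist of K\"ahler classes for large $r$, by the recent proofs of the conjectures of Nagata and Nagata--Biran \cite{oai}. We do not use those results.
\end{remark}

\subsection{Relationship to $K$-stability}

Let $L$ be an ample $\mathbb Q$-line bundle on a smooth projective surface $X$, and write
\[
V:=L^2,\qquad\lambda:=K_X\cdot L/V .
\]
Let $(\cX,\cL)$ be a normal ample \textbf{test configuration} for $(X,L)$, compactified over $\prj^1$, and put $K^{\log}:=K_{\cX/\prj^1}+\cX_{0,\mathrm{red}}-\cX_0$. Following \cite{bhj}, its \textbf{non-Archimedean Mabuchi functional} and \textbf{$J$-functional} are
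\[
\MNA:=\frac1V\Big(K^{\log}\cdot\cL^2-\frac{2\lambda}3\cL^3\Big),\qquad
\JNA:=\frac1V\Big(\cL\cdot L^2-\frac13\cL^3\Big).
\]
The product $\cL\cdot L^2$ is computed on a model dominating $X\times\prj^1$. Both numbers are unchanged if we pull $\cL$ back to a higher model or add a multiple of $\cX_0$ to it. The pair $(X,L)$ is \textbf{uniformly $K$-stable} if there is $\gamma>0$ such that $\MNA\ge\gamma\JNA$ for all test configurations \cite{bhj,der16}. For a real K\"ahler class $L$ one makes the same definition with relatively K\"ahler classes $\cL$.

All the analysis that we need is contained in the following theorem, which builds on work of Chen--Cheng \cite{cc} and C.~Li \cite{li}.

\begin{theorem}[Trusiani]\label{ytd}
Let $X$ be a projective manifold without non-zero holomorphic vector fields, and let $L$ be a K\"ahler class. If $(X,L)$ is uniformly $K$-stable, then $L$ contains a cscK metric.
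\end{theorem}

This is \cite[Theorem A]{tru1} for rational $L$ and \cite{tru2} in general. Our results for rational weights use only \cite{tru1}. Uniformity is essential, in view of the counterexample in \cite{liu}.

The difficulty is to verify the hypothesis. The criterion of Chen and Weinkove \cite{chen00,wei} requires $K_X$ to be ample. Those of Dervan \cite{der15} and K.~Zhang \cite{zhang} require $K_X+cL$ to be nef, where $c$ is controlled by the $\alpha$- or $\delta$-invariant of $L$. On a blow-up this forces $c\ge1/\min e_i$, which is too large in our range. We prove instead a criterion in which the exceptional curves play no role.

\begin{definition}
Let $C\subset X$ be an irreducible curve of geometric genus $g(C)$. We call $C$ \textbf{steep} if $K_X\cdot C>\lambda\,L\cdot C$. The \textbf{defect} of $C$ is
\[
\delta(C):=\max\{0,\ K_X\cdot C-2g(C)+2\}.
\]
\end{definition}

Let $q(X)=h^1(X,\mathcal O_X)$. Let $a(L)$ be Tian's $\alpha$-invariant, that is, the supremum of those $t$ for which $(X,tD)$ is log canonical for every effective $D\sim_{\mathbb Q}L$.

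\begin{theorem}\label{crit}
Let $L$ be an ample $\mathbb Q$-line bundle on a smooth projective surface $X$, with $K_X\cdot L\ge0$. Let $\theta,\nu\ge0$, and suppose that every steep curve $C$ satisfies
\[
g(C)>q(X),\qquad\delta(C)\le\theta\,L\cdot C,\qquad\delta(C)\le\nu\,(L\cdot C)^2 .
\]
If
\[
\gamma:=\frac12\left(\frac{a(L)}{1+\nu V}-\frac47\,(\theta+\nu\lambda V)\right)>0,
\]
then $\MNA\ge\gamma\JNA$ for every test configuration of $(X,L)$.
\end{theorem}

We write $\MNA$ as an integral over a path of Zariski decompositions (\S\ref{secformula}). The main step is a lower bound for the integrand (\S\ref{seccrit}). On a blow-up, $K_X$ is far from nef. However, its degree on a steep curve is bounded, up to the defect, by the degree of a \textit{nef} adjoint divisor on the strict transform of that curve. The Hodge index theorem can be applied to this adjoint divisor. Finally, curves through very general points move with the points, and this makes their defects small (\S\ref{seccurves}).

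\begin{remark}
Hashimoto \cite{has} deduced from the large twist theorem that the Donaldson--Futaki invariant is always bounded below by a negative multiple of the norm of the test configuration. In the situation of Theorem \ref{plane} we obtain $\MNA\ge\JNA/40$, whatever the number of points and the weights. For all the classes in Theorems \ref{main} and \ref{plane}, the least twist $\tilde R_\alpha$ considered in \cite{chen,has} is zero.
\end{remark}

\subsection{Some open problems}

Our theorems do not reach the boundary of the K\"ahler cone. For the plane, what happens there is tied to open questions about plane curves.

\begin{corollary}\label{conj}
Let $X$ be the blow-up of $\prj^2$ at very general points, and consider the following statements.
\begin{enumerate}
\item Every irreducible curve $C\subset X$ with $g(C)\ge1$ satisfies $K_X\cdot C\le2g(C)-2$.
\item Every K\"ahler class $L$ on $X$ with $K_X\cdot L\ge0$ contains a cscK metric.
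\item Every irreducible curve on $X$ of negative self-intersection has arithmetic genus at most one.
\end{enumerate}
Then $1\Rightarrow2\Rightarrow3$.
\end{corollary}

Curves of genus $g$ in the class of $C$ form a family of expected dimension $g-1-K_X\cdot C$, so statement 1 is what a dimension count predicts. Statement 3 is the $(-1)$-curves conjecture for curves of arithmetic genus at least two. We do not prove any of the three statements.

\begin{question}
Does the SHGH conjecture imply statement 2 of Corollary \ref{conj}?
\end{question}

Our argument uses the Hodge index theorem in a way that is special to surfaces.

\begin{question}
Is there an analogue of Theorem \ref{main} in higher dimensions, in which the blow-up may again remove almost all of the volume?
\end{question}

\section{The Mabuchi functional as an integral of Zariski decompositions}\label{secformula}

In this section $L$ is an ample $\mathbb Q$-line bundle on a smooth projective surface $X$. The formula that we derive extends the slope formula of Ross--Thomas \cite{rt}. It is obtained by differentiating a volume in the direction of the canonical class, as in \cite{bj,dl}.

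Fix a normal ample test configuration. After pulling back, we may assume that $\cX$ is smooth and dominates $X\times\prj^1$, and that $\cL$ is relatively semiample. Write
\[
\cX_0=\sum_{j\ge0}n_j\cE_j,\qquad\cL=L+\sum_{j\ge0}n_j\varphi_j\cE_j ,
\]
where $\cE_0$ is the strict transform of $X\times\{0\}$ and $n_0=1$. After adding a multiple of $\cX_0$, we may assume that all $\varphi_j$ are positive and that $\cL$ is nef and big. Put $T:=\varphi_0$.

We recall the following facts from \cite[\S4]{bhj}. The restriction $v_j$ of $n_j^{-1}\ord_{\cE_j}$ to $\cx(X)$ is trivial for $j=0$. For $j\neq0$ it equals $c_j\ord_{F_j}$, where $c_j\in\mathbb Q_{>0}$ and $F_j$ is a prime divisor over $X$. If $t$ is the coordinate on $\prj^1$, then
\[
\ord_{\cE_j}\Big(\sum_pf_pt^p\Big)=n_j\min_p\big(v_j(f_p)+p\big)\qquad\text{for }f_p\in\cx(X).
\]
Finally, if $A(F)$ denotes the log discrepancy of $F$ with respect to $X$, then
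\begin{equation}\label{klog}
K^{\log}=K_X+\sum_{j\neq0}n_jc_jA(F_j)\,\cE_j .
\end{equation}

Choose a birational morphism $\pi:X'\to X$ from a smooth surface on which all the $F_j$ are curves. For each $F$ among the $F_j$ and each $\tau\in[0,T]$, set
\[
\zeta_F(\tau):=\max_{j:\,F_j=F}\frac{\tau-\varphi_j}{c_j},\qquad Z_\tau:=\sum_F\max\{0,\zeta_F(\tau)\}\,F .
\]
The coefficients of $Z_\tau$ are convex and piecewise linear in $\tau$, and $Z_0=0$.

The divisor $L-Z_T$ is $\mathbb Q$-linearly equivalent to an effective one. Indeed, by relative semiampleness some multiple $k\cL$ has a section $t^{-p}s$ over $\cx$, with $s\in H^0(X,kL)$, that does not vanish along $\cE_0$. Then $p=kT$, and regularity along $\cE_j$ gives $v_j(s)\ge k(T-\varphi_j)$. By convexity, $L-Z_\tau$ is big for $0\le\tau<T$. Let
\[
L-Z_\tau=P_\tau+\Gamma_\tau
\]
be its Zariski decomposition, with $P_\tau$ nef and big. Define
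\[
h_\tau:=\sum_{\zeta_F(\tau)>0}A(F)\,P_\tau\cdot F,\qquad x_\tau:=K_X\cdot P_\tau+h_\tau .
\]

\begin{lemma}\label{formula}
We have
\[
\MNA=\frac2V\int_0^T\big(x_\tau-\lambda P_\tau^2\big)\,d\tau,\qquad\JNA=\int_0^T\Big(1-\frac{P_\tau^2}V\Big)\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $\epsilon$ be a small rational number and let $k$ be sufficiently divisible. We decompose $H^0(\cX,k(\cL+\epsilon K^{\log}))$ into weight spaces. By (\ref{klog}), these consist of the sections $t^{-p}s$ with $0\le p\le kT$, where $s\in H^0(X,k(L+\epsilon K_X))$ satisfies
\[
\ord_F(s)\ge k\big(\zeta_F(p/k)-\epsilon A(F)\big)\qquad\text{for all }F .
\]
Summing the dimensions over $p$ and letting $k\to\infty$, we obtain by dominated convergence
\begin{equation}\label{volume}
\vol(\cL+\epsilon K^{\log})=3\int_0^T\vol\Big(L+\epsilon K_X-\sum_F\max\{0,\zeta_F(\tau)-\epsilon A(F)\}\,F\Big)\,d\tau .
\end{equation}
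At $\epsilon=0$ this reads $\cL^3=3\int_0^TP_\tau^2\,d\tau$. Since $\cL\cdot L^2=TV$, the formula for $\JNA$ follows.

We now differentiate (\ref{volume}) at $\epsilon=0$, using the differentiability of the volume on the big cone \cite{bfj}. The derivative of the left hand side is $3K^{\log}\cdot\cL^2$, because $\cL$ is nef and big. For all but finitely many $\tau$, the derivative of the integrand is $2x_\tau$. The volume is locally Lipschitz, so we may differentiate under the integral sign. Thus $K^{\log}\cdot\cL^2=2\int_0^Tx_\tau\,d\tau$, which gives the formula for $\MNA$.
\end{proof}

We need two properties of the integrand.

\begin{lemma}\label{integrand}
\begin{enumerate}
\item Let $D_\tau$ be the reduced sum of the $\pi$-exceptional curves and the components of $Z_\tau+\Gamma_\tau$. Then $x_\tau=(K_{X'}+D_\tau)\cdot P_\tau$.
\item For almost every $\tau\in(0,T)$,
\[
h_\tau\ge a(L)\Big(L\cdot P_\tau-P_\tau^2-\frac{T-\tau}2\,\frac d{d\tau}P_\tau^2\Big).
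\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $K_{X'}+D_\tau=K_X+\sum_{F\subset D_\tau}A(F)F$. For the first claim it therefore suffices to show that $P_\tau\cdot F=0$ for each component $F$ of $D_\tau$ that does not appear in $Z_\tau$. This is clear if $F$ appears in $\Gamma_\tau$. Otherwise $F$ is $\pi$-exceptional, and $0\le P_\tau\cdot F=-(Z_\tau+\Gamma_\tau)\cdot F\le0$.

For the second claim, let $z_F(\tau)$ be the coefficient of $F$ in $Z_\tau$. Since $L-Z_T$ is $\mathbb Q$-effective, the definition of $a(L)$ and the convexity of $z_F$ give
\[
A(F)\ge a(L)\,z_F(T)\ge a(L)\big(z_F(\tau)+(T-\tau)z_F'(\tau)\big).
\]
Multiply by $P_\tau\cdot F\ge0$ and sum over those $F$ with $z_F(\tau)>0$. For almost every $\tau$, the other $F$ have $z_F'(\tau)=0$. It remains to note that $Z_\tau\cdot P_\tau=L\cdot P_\tau-P_\tau^2$ and $\frac d{d\tau}P_\tau^2=-2Z_\tau'\cdot P_\tau$.
\end{proof}

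\section{Proof of Theorem \ref{crit}}\label{seccrit}

We assume the hypotheses of Theorem \ref{crit} and put $\kappa:=\theta+\nu\lambda V$. Adjunction gives, for every irreducible curve,
\begin{equation}\label{selfint}
C^2=2p_a(C)-2-K_X\cdot C\ge-\delta(C).
\end{equation}

\subsection{A lower bound for the integrand}

By the \textit{closed positive cone} of a surface we mean the set of classes with non-negative square and non-negative degree against an ample class. The following is the two-dimensional case of the reverse Khovanskii--Teissier inequality (cf.~\cite{lx}).

\begin{lemma}\label{rkt}
If $\Pi,P,B$ lie in the closed positive cone and $P^2>0$, then $(\Pi\cdot B)\,P^2\le2(\Pi\cdot P)(P\cdot B)$.
\end{lemma}

\begin{proof}
The class $B':=2(P\cdot B)P/P^2-B$ satisfies $B'^2=B^2\ge0$ and $B'\cdot P=B\cdot P\ge0$. By the Hodge index theorem it lies in the closed positive cone, and hence $\Pi\cdot B'\ge0$.
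\end{proof}

\begin{proposition}\label{level}
Let $\pi:X'\to X$ be a birational morphism from a smooth projective surface. Let $Z$ be an effective $\mathbb R$-divisor on $X'$ such that $P:=L-Z$ is nef and big. Let $D$ be a reduced divisor containing the support of $Z$ and all $\pi$-exceptional curves. Put
\[
x:=(K_{X'}+D)\cdot P,\qquad h:=x-K_X\cdot P,\qquad b:=V-L\cdot P .
\]
Then
\begin{equation}\label{levelineq}
x-\lambda P^2\ge\frac{P^2}V\Big(\frac h{1+\nu V}-\kappa b\Big).
\end{equation}
\end{proposition}

\begin{proof}
The divisor $K_{X'}+D-K_X$ is effective, so $h\ge0$. Also $0<P^2\le L\cdot P\le V$. Write
\[
\pi_*Z=Z_1+\xi,\qquad\xi=\sum_Ct_CC ,
\]
where the components of $\xi$ are steep and those of $Z_1$ are not. Set
\[
u:=L\cdot\xi,\qquad W:=V-L\cdot Z_1=L\cdot P+u,\qquad G:=\sum_Ct_C\big(2g(C)-2\big).
\]
Then $0\le u\le b\le V$ and $0<W\le V$. We have $K_X\cdot Z_1\le\lambda L\cdot Z_1$ and $K_X\cdot\xi\le G+\theta u$. Since $K_X\cdot P=\lambda V-K_X\cdot Z_1-K_X\cdot\xi$, it follows that
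\begin{equation}\label{first}
x\ge\lambda W+h-\theta u-G .
\end{equation}
If $\xi=0$, this gives $x\ge\lambda P^2+h$, which implies (\ref{levelineq}). We assume from now on that $\xi\ne0$, and bound $G$ in terms of $x$.

\medskip
\textit{Step 1: a nef adjoint divisor.} Nothing changes if we blow up $X'$ further, pull back $Z$, and add the new exceptional curves to $D$. So we may assume that the strict transforms $\tilde C$ of the components of $\xi$ are smooth and disjoint. Let $\Delta\le D$ be their sum. The exact sequence
\[
H^0(K_{X'}+\tilde C)\to H^0(K_{\tilde C})\to H^1(K_{X'})
\]
and the hypothesis $g(C)>q(X)$ show that $K_{X'}+\Delta$ is linearly equivalent to an effective divisor.

Suppose that $(K_{X'}+\Delta)\cdot\Gamma<0$ for an irreducible curve $\Gamma$. Then $\Gamma^2<0$. Moreover $\Gamma$ is not a component of $\Delta$, since $(K_{X'}+\Delta)\cdot\tilde C=2g(C)-2\ge0$. Hence $K_{X'}\cdot\Gamma<-\Delta\cdot\Gamma\le0$, so $\Gamma$ is a $(-1)$-curve disjoint from $\Delta$. We contract $\Gamma$ and repeat. After finitely many steps the adjoint divisor is nef. Let $\Pi$ be its pullback to $X'$. Then $K_{X'}+\Delta-\Pi$ is effective, and $\Pi\cdot\tilde C=2g(C)-2$ for each component of $\Delta$. As $\Pi$ and $P$ are nef, we conclude that
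\begin{equation}\label{adjoint}
0\le\Pi\cdot P\le x,\qquad G\le\Pi\cdot\xi .
\end{equation}

\textit{Step 2: the Hodge index theorem.} Distinct curves meet non-negatively, so (\ref{selfint}) gives
\[
\xi^2\ge-\sum_Ct_C^2\,\delta(C)\ge-\nu\sum_C(t_CL\cdot C)^2\ge-\nu u^2 .
\]
Therefore $B:=\xi+\frac12\nu uL$ lies in the closed positive cone.

We estimate $P\cdot\xi$ in two ways. First, $Z_1\cdot\xi\ge0$ implies
\[
P\cdot\xi=u-Z_1\cdot\xi-\xi^2\le u+\nu u^2 .
\]
Second, $Z-\pi^*\pi_*Z$ is effective by the negativity lemma, because $P$ is nef. Hence $Z-\pi^*\xi$ is effective, and
\[
P\cdot\xi\le P\cdot Z=L\cdot P-P^2 .
\]
Adding the two estimates and using $W=L\cdot P+u$, we get
\[
2P\cdot B=2P\cdot\xi+\nu u\,L\cdot P\le W-P^2+\nu uW .
\]
Together with (\ref{adjoint}) and Lemma \ref{rkt}, this yields
\begin{equation}\label{second}
G\,P^2\le(\Pi\cdot B)\,P^2\le x\,\big(W-P^2+\nu uW\big).
\end{equation}

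\textit{Step 3: conclusion.} Multiply (\ref{first}) by $P^2$ and insert (\ref{second}). The terms $xP^2$ cancel, and we are left with
\[
x\,W(1+\nu u)\ge P^2\,(\lambda W+h-\theta u).
\]
Since $W\le V$, we have $h/W\ge h/V$ and $u/W=1-L\cdot P/W\le b/V$. Thus
\[
(x-\lambda P^2)(1+\nu u)\ge\frac{P^2}V\big(h-\theta b-\nu\lambda Vu\big)\ge\frac{P^2}V\,(h-\kappa b).
\]
Now (\ref{levelineq}) follows from $1\le1+\nu u\le1+\nu V$.
\end{proof}

\subsection{Integrating the lower bound}

We return to the notation of \S\ref{secformula}. By the first part of Lemma \ref{integrand}, Proposition \ref{level} applies to $Z=Z_\tau+\Gamma_\tau$ and $D=D_\tau$, with $x=x_\tau$ and $h=h_\tau$. Put
\[
y(\tau):=\sqrt{P_\tau^2/V}\in(0,1],\qquad a':=\frac{a(L)}{1+\nu V}.
\]
The function $y^2$ is Lipschitz and $y(0)=1$. The Hodge index theorem gives $L\cdot P_\tau\ge Vy$, so that $b\le V(1-y)$. Combining Lemma \ref{formula}, Proposition \ref{level} and the second part of Lemma \ref{integrand}, we obtain
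\[
\MNA\ge2\int_0^Ty^2\Big(a'\big(y-y^2-(T-\tau)yy'\big)-\kappa(1-y)\Big)\,d\tau .
\]
Integration by parts gives $-\int_0^T(T-\tau)y^3y'\,d\tau=\frac14\int_0^T(1-y^4)\,d\tau$. Therefore
\[
\MNA\ge2\int_0^T(1-y)\big(a'f(y)-\kappa y^2\big)\,d\tau,\qquad f(y):=\frac{1+y+y^2+5y^3}4 .
\]
For $0\le y\le1$ we have $4f(y)\ge1+y$, and also
\[
4f(y)-7y^2=1+y(1-y)(1-5y)\ge1-4y(1-y)\ge0 .
\]
Since $a'-\frac47\kappa=2\gamma>0$, it follows that
\[
\MNA\ge4\gamma\int_0^T(1-y)f(y)\,d\tau\ge\gamma\int_0^T(1-y^2)\,d\tau=\gamma\JNA .
\]
This proves Theorem \ref{crit}. \qed

\section{Curves through very general points}\label{seccurves}

\begin{notation}
In this section $H$ is very ample, $N:=H^2$, and $X$ is the blow-up of $Y$ at very general points. For an irreducible curve $C\subset X$ other than the $E_i$, we write
\[
d:=H\cdot C\ge1,\qquad m_i:=E_i\cdot C,\qquad g:=g(C),\qquad\delta:=\delta(C).
\]
Thus $m_i$ is the multiplicity of $\sigma(C)$ at $p_i$, and $0\le m_i\le d$.
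\end{notation}

The idea of differentiating a curve with respect to a point on it is due to Ein--Lazarsfeld \cite{el} and G.~Xu \cite{xu}. The refinement by gonality appears in \cite{bas,kss}, and the treatment of rational curves goes back to de Fernex \cite{df}. We give proofs in the form that we need, starting with a standard fact (cf.~\cite{ac}).

\begin{lemma}\label{normal}
Suppose that a smooth projective surface $S$ carries a family of dimension at least $k\ge1$ of irreducible curves of geometric genus $g$ and numerical class $\beta$. Then the normalisation of some member carries a line bundle of degree at most $2g-2-K_S\cdot\beta$ with at least $k$ independent sections.
\end{lemma}

\begin{proof}
After shrinking, we may assume that the base of the family is a smooth locally closed subvariety of the Hilbert scheme, and that the curves have a simultaneous normalisation. Let $f:\tilde\Gamma\to\Gamma\subset S$ be the normalisation of a member. Its normal sheaf $\mathcal N_f=f^*T_S/T_{\tilde\Gamma}$ has degree $2g-2-K_S\cdot\beta$. A non-zero tangent vector to the base gives a non-zero section of $\mathcal O_\Gamma(\Gamma)$. It also gives a section of $\mathcal N_f$, and the two agree over the smooth locus of $\Gamma$. Hence the tangent space of the base injects into the space of sections of the line bundle $\mathcal N_f/\mathrm{torsion}$.
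\end{proof}

\begin{lemma}\label{moving}
Let $C\subset X$ be an irreducible curve other than the $E_i$.
\begin{enumerate}
\item If $m_i\ge1$, then $\delta\le m_i$.
\item If $g\ge1$ and $\delta>0$, then $m_i=1$ for at most one index $i$.
\item If $\delta>0$ and $m_i\ge2$, then $g\le(m_i-\delta-1)(d-1)$ and $m_i-\delta\geq1$.
\item If $Y=\prj^2$ and $g=0$, then $K_X\cdot C\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a numerical class on $Y$, a genus, and multiplicities $m_1,\dots,m_r$. The configurations of points for which there is an irreducible curve with these invariants form a constructible subset of $Y^r$. There are countably many such subsets. We take the points $p_i$ outside the closures of those that are not dense. Then, for the invariants of our curve $C$, a curve exists for every configuration in a non-empty Zariski open set $U\subset Y^r$. All four claims involve only these invariants, and in the first three we may assume that $\delta>0$.

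Let $I$ be a set of indices with $m_i\ge1$ for $i\in I$. Fix the points with index outside $I$ at the coordinates of some element of $U$, and let $S$ be the blow-up of $Y$ at these points. As the remaining points vary, we obtain a constructible family of curves of genus $g$ on $S$, in a class $\beta$ with
\[
2g-2-K_S\cdot\beta=\sum_{i\in I}m_i-\delta .
\]
The moving points have $2|I|$ parameters. On a fixed curve, a point of multiplicity one has one parameter and a singular point has none. So the family has dimension at least $|I|$, and at least $2$ if $I=\{i\}$ with $m_i\ge2$. We now apply Lemma \ref{normal}.

Taking $I=\{i\}$ gives $m_i-\delta\ge0$, which is the first claim. If $I$ consists of two indices of multiplicity one, we get a line bundle of degree at most $2-\delta\le1$ with two sections. This forces $g=0$ and proves the second claim.

If $I=\{i\}$ and $m_i\ge2$, we get a map of some degree $k$ with $1\le k\le m_i-\delta$ from the normalised curve to $\prj^1$. A general pencil in $|H|$ gives another map to $\prj^1$, of degree $d$, which separates the points of a general fibre of the first. Together they map the curve birationally onto a curve of bidegree $(k,d)$ in $\prj^1\times\prj^1$. Hence $g\le(k-1)(d-1)$, which proves the third claim.

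Finally, let $Y=\prj^2$ and $g=0$. Among configurations of distinct points, those whose blow-up receives a stable map of genus zero in the class of $C$ form a closed set, by the properness of the space of stable maps. This set contains $U$, so it contains a configuration lying on a smooth cubic. The strict transform of the cubic is an irreducible anticanonical curve of genus one. It cannot be the image of a component of a stable map of genus zero, and so $-K_X\cdot C\ge0$.
\end{proof}

By (\ref{selfint}) and the Hodge index theorem on $Y$,
\begin{equation}\label{squares}
\sum_im_i^2=\sigma(C)^2-C^2\le\frac{d^2}N+\delta .
\end{equation}
Let $L$ be as in (\ref{class}), with real weights and $V=L^2>0$. The Cauchy--Schwarz inequality gives
\[
\sum_ie_im_i\le d\sqrt{\Big(1-\frac VN\Big)\Big(1+\frac{N\delta}{d^2}\Big)}\le d-\frac{Vd}{2N}+\frac{N\delta}{2d},
\]
and therefore
\begin{equation}\label{degree}
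L\cdot C\ge\frac{Vd}{2N}-\frac{N\delta}{2d}.
\end{equation}

\begin{lemma}\label{defective}
Suppose that $g\ge1$, $\delta>0$ and $\sum m_i\ge2$. Then some $m_i$ is at least $2$, and the least such multiplicity $m$ satisfies
\[
\delta+2\le m\le d,\qquad\sum_im_i\le\frac{d^2}{Nm}+2,\qquad\delta\,(K_X\cdot C)\le\frac{m^2d}2 .
\]
\end{lemma}

\begin{proof}
At most one $m_i$ equals $1$ by Lemma \ref{moving}, so $m$ exists. The same lemma gives $1\le g\le(m-\delta-1)(d-1)$, whence $\delta+2\le m$. By (\ref{squares}),
\[
\sum_im_i\le1+\frac1m\sum_im_i^2\le\frac{d^2}{Nm}+2 .
\]
Since $\delta\le d$, we have
\[
K_X\cdot C=2g-2+\delta\le2(m-\delta-1)(d-1)+\delta\le2(m-\delta)d .
\]
The last inequality of the lemma now follows from $\delta(m-\delta)\le m^2/4$.
\end{proof}

We also need a bound for the $\alpha$-invariant that does not depend on the points or the weights.

\begin{lemma}\label{alpha}
If the class $L$ in (\ref{class}) is rational and ample, then $a(L)\ge1/N$.
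\end{lemma}

\begin{proof}
Let $D\sim_{\mathbb Q}L$ be effective and put $\Theta:=\sigma_*D/N$. Since $\sigma_*D\sim_{\mathbb Q}H$ and $H$ is very ample, $\Theta$ has multiplicity at most one at every point. In particular $(Y,\Theta)$ is log canonical. Let $\tilde\Theta$ be the strict transform of $\Theta$. Then $\tilde\Theta\cdot E_i\le1$, so by inversion of adjunction $(X,\tilde\Theta+\sum E_i)$ is log canonical near each $E_i$, and hence everywhere. Finally, $D/N\le\sigma^*\Theta\le\tilde\Theta+\sum E_i$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{plane}}

\subsection{Reduction to rational weights}

\begin{lemma}\label{real}
Let $X$ be a projective surface without non-zero holomorphic vector fields, and let $\gamma>0$. Suppose that an ample real class $L$ is a limit of ample rational classes $L_k$, each of which satisfies $\MNA\ge\gamma\JNA$ for all test configurations. Then $L$ contains a cscK metric.
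\end{lemma}

\begin{proof}
A test configuration for $L$ can be pulled back to a smooth projective model $\cX$ dominating $X\times\prj^1$. There $\cL$ is relatively nef, and it is the sum of $L$ and an $\mathbb R$-divisor supported on $\cX_0$. It is a limit of relatively ample classes of the same form. Since relative ampleness is open, $\cL$ is also a limit of test configurations on $\cX$ for the classes $L_k$. The numbers $\MNA$ and $\JNA$ depend continuously on the class, so $\MNA\ge\gamma\JNA$ holds for $\cL$. Now apply Theorem \ref{ytd}.
\end{proof}

The hypotheses of both theorems are preserved when the weights are increased slightly, and in this way they can be made rational. Holomorphic vector fields on $X$ correspond to those on $Y$ that vanish at all the $p_i$, so there are none if $r\ge h^0(Y,T_Y)$. It therefore suffices to prove three things:
\begin{enumerate}
\item the class $L$ is ample;
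\item the hypotheses force $r\ge h^0(Y,T_Y)$;
\item for rational weights, Theorem \ref{crit} applies with $\gamma$ bounded below independently of the weights.
\end{enumerate}
Since $L^2>0$, the Nakai--Moishezon criterion for real classes \cite{cp} reduces the first point to showing that $L\cdot C>0$ for all irreducible curves $C$. The curves $E_i$ have $L\cdot E_i>0$ and are not steep, so we may ignore them.

\begin{notation}
We write $e:=\max e_i$ and $\ell:=L\cdot C$. We take $\theta$ and $\nu$ to be the suprema of $\delta/\ell$ and $\delta/\ell^2$ over the steep curves with $\delta>0$, and zero if there are none.
\end{notation}

A steep curve has $\lambda<K_X\cdot C/\ell$. So if Lemma \ref{defective} applies to it, then
\begin{equation}\label{three}
\frac\delta\ell\le\frac m\ell,\qquad
\frac{\delta}{\ell^2}\,\lambda V\le\frac12\Big(\frac m\ell\Big)^2\,\frac{Vd}\ell,\qquad
\frac\delta{\ell^2}\,V\le\frac1d\cdot\frac m\ell\cdot\frac{Vd}\ell .
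\end{equation}
Everything thus comes down to bounding $m/\ell$ and $Vd/\ell$.

\subsection{An arbitrary surface}

We prove Theorem \ref{main}. Replacing $H$ by a multiple only changes $R$, so we assume that $H$ is very ample. Choose $c\ge1$ such that $cH\pm K_Y$ are both nef, and take
\[
R\ge64\,cN+8N\big(2q(Y)+1\big).
\]
We shall enlarge $R$ once more at the end. By (\ref{hyp}) we have $e<V/R\le N/R\le1/8$. Hence $r>R^2/N$, which is at least $h^0(Y,T_Y)$ for large $R$.

We first claim that every irreducible curve $C$ other than the $E_i$ satisfies
\begin{equation}\label{gendegree}
\ell\ge\frac{Vd}{4N}.
\end{equation}
If $e\sum m_i\le d/2$, then $\ell\ge d/2$, and the claim holds because $V\le N$. Otherwise let $m_0$ be the least positive multiplicity. Lemma \ref{moving} gives $\delta\le m_0$, so (\ref{squares}) implies
\[
\frac d{2e}<\sum_im_i\le\frac{d^2}{Nm_0}+1\le\frac{d^2}{Nm_0}+\frac d{4e}.
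\]
Thus $\delta\le m_0<4ed/N$. It follows that $N\delta/(2d)\le2e\le2V/R\le Vd/(4N)$, and (\ref{gendegree}) follows from (\ref{degree}). In particular $L$ is ample.

Next, $K_X\cdot L\ge R-cN\ge R/2$. By (\ref{gendegree}), a steep curve therefore satisfies
\begin{equation}\label{steep}
K_X\cdot C>\frac R{2V}\,\ell\ge\frac{Rd}{8N},\qquad\text{and so}\qquad
\sum_im_i\ge K_X\cdot C-cd>\frac{Rd}{16N}\ge4 .
\end{equation}
Some $m_i$ is then positive, so $\delta\le d$ by Lemma \ref{moving}. Consequently
\[
2g-2\ge K_X\cdot C-\delta>\Big(\frac R{8N}-1\Big)d\ge2q(Y).
\]
As $q(X)=q(Y)$, every steep curve has $g>q(X)$.

Now let $C$ be steep with $\delta>0$, so that Lemma \ref{defective} applies. We claim that $m/\ell\le64/R$. There are two cases.

If $e\sum m_i\le d/2$, then $\ell\ge d/2$. By (\ref{steep}) and Lemma \ref{defective},
\[
\frac{Rd}{16N}<\frac{d^2}{Nm}+2\le\frac{d^2}{Nm}+\frac{Rd}{32N}.
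\]
Hence $m<32d/R\le64\ell/R$.

If $e\sum m_i>d/2$, then Lemma \ref{defective} gives
\[
\frac d{2e}<\frac{d^2}{Nm}+2\le\frac{d^2}{Nm}+\frac d{4e}.
\]
Hence $m<4ed/N$, and (\ref{gendegree}) gives $m/\ell\le16e/V<16/R$. This proves the claim.

Inserting the claim and $Vd/\ell\le4N$ into (\ref{three}), we find
\[
\theta\le\frac{64}R,\qquad\nu\lambda V\le2N\Big(\frac{64}R\Big)^2,\qquad\nu V\le\frac{256N}R .
\]
For rational weights, Lemma \ref{alpha} gives $a(L)\ge1/N$. So Theorem \ref{crit} applies with $\gamma\ge1/(4N)$ once $R$ is large enough in terms of $N$. This proves Theorem \ref{main}. \qed

\subsection{The projective plane}

We prove Theorem \ref{plane}. Here $N=1$, $q(X)=0$ and $K_X\cdot L=\sum e_i-3\ge0$. Also $e<V/6\le1/6$, so $r>18>h^0(\prj^2,T_{\prj^2})$.

A curve with $K_X\cdot C\le0$ has $\sum m_i\le3d$. It therefore has $\ell\ge d(1-3e)>0$, and it is not steep. A curve with $K_X\cdot C>0$ has $g\ge1$ by Lemma \ref{moving}. If moreover $\delta=0$, then $C^2\ge0$ by (\ref{selfint}), and $\ell>0$ by the Hodge index theorem, since $L^2>0$ and $L\cdot H>0$.

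It remains to consider a curve with $K_X\cdot C>0$ and $\delta>0$. Then $\sum m_i\ge3d+1$, and Lemma \ref{defective} applies. It gives $3d+1\le d^2/m+2$, so that
\[
m\le\frac{d^2}{3d-1}<\frac{d+1}3 .
\]
As $m$ is an integer and $m\ge\delta+2\ge3$, we get $m\le d/3$ and $d\ge9$. By (\ref{degree}),
\begin{equation}\label{planedegree}
Vd\le2\ell+\frac\delta d\le2\ell+\frac m9 .
\end{equation}
On the other hand, Lemma \ref{defective} gives $\ell\ge d-e(d^2/m+2)$. We multiply this by $m/d$, and use $e<V/6$ and $2m/d\le2/3\le2d/27$ to obtain
\[
m\le\frac md\,\ell+\frac{29}{27}\,ed\le\frac md\,\ell+\frac9{50}\,Vd\le\Big(\frac md+\frac9{25}\Big)\ell+\frac m{50}.
\]
This shows that $\ell>0$, and completes the proof that $L$ is ample. Using $m/d\le1/3$ and then (\ref{planedegree}), we deduce
\[
\frac m\ell\le\frac{50}{49}\cdot\frac{52}{75}<\frac34,\qquad\frac{Vd}\ell\le\frac{25}{12}.
\]
By (\ref{three}) and $d\ge9$,
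\[
\theta\le\frac34,\qquad\nu\lambda V\le\frac9{32}\cdot\frac{25}{12}<\frac35,\qquad\nu V\le\frac19\cdot\frac34\cdot\frac{25}{12}<\frac15 .
\]
For rational weights, $a(L)\ge1$ by Lemma \ref{alpha}. Every steep curve has $g\ge1>q(X)$, so Theorem \ref{crit} applies with
\[
\gamma\ge\frac12\Big(\frac56-\frac47\cdot\frac{27}{20}\Big)=\frac{13}{420}>\frac1{40}.
\]
This proves Theorem \ref{plane}. \qed

\section{Proof of Corollaries \ref{equal} and \ref{conj}}

For $e$ in the interval of Corollary \ref{equal}, we have $re\ge R$ and
\[
H^2-re^2=r\Big(\sqrt{H^2/r}-e\Big)\Big(\sqrt{H^2/r}+e\Big)>2Re .
\]
So Theorem \ref{main} applies. For the plane, Theorem \ref{plane} applies when $R=3$. This proves Corollary \ref{equal}.

We turn to Corollary \ref{conj}. Assume statement 1, and let $L$ be a K\"ahler class with $K_X\cdot L\ge0$. After scaling, $L=H-\sum e_iE_i$ with $\sum e_i\ge3$ and $\sum e_i^2<1$. This forces $r\ge10$, so $X$ has no non-zero holomorphic vector fields. Increase the weights slightly so that they become rational and the class remains ample. Steep curves have $g\ge1$ by Lemma \ref{moving}, and hence zero defect by assumption. Theorem \ref{crit} applies with $\theta=\nu=0$, and $\gamma\ge1/2$ by Lemma \ref{alpha}. Statement 2 follows from Lemma \ref{real}.

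The implication $2\Rightarrow3$ is the destabilising argument of Panov--Ross \cite{pr}, together with a check of the sign of the scalar curvature. Suppose that $C$ is an irreducible curve with $C^2<0$ and $p_a(C)\ge2$. Choose an ample divisor $L'$, and let $t_0>0$ be the rational number for which $L_0:=L'+t_0C$ satisfies $L_0\cdot C=0$. Then $L_0$ is nef and big, and $L_t:=L_0-tC$ is ample for $0<t\le t_0$. Since $X$ is rational, $h^0(K_X+C)=p_a(C)\ge2$, so $|K_X+C|$ has a non-zero moving part. Thus
\[
K_X\cdot L_0=(K_X+C)\cdot L_0>0,
\]
and $K_X\cdot L_t>0$ for small $t$. Put $\lambda_t:=K_X\cdot L_t/L_t^2$.

Suppose that $t$ and $c$ are positive rational numbers with $t+c\le t_0$, and that $L_t$ contains a cscK metric. Then the slope inequality of Ross--Thomas \cite{rt} for the divisor $C$ states that
\[
\int_0^c\Big((K_X+C)\cdot(L_t-sC)-\lambda_t(L_t-sC)^2\Big)\,ds\ge0 .
\]
At $t=0$ the integrand equals $-(2p_a(C)-2)s+\lambda_0|C^2|s^2$. The integral is therefore negative for some small $c$, and by continuity it stays negative for small $t>0$. For such rational $t$, the class $L_t$ contradicts statement 2. \qed

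\end{document}
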